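\documentclass[a4paper,11pt,reqno]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\sV}{\mathsf V}
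\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Err}{Err}

\title{\bf Optimal homogenization rate for viscous scalar conservation laws
via deterministic particle method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the rate of convergence in the homogenization of scalar conservation laws whose flux oscillates on the scale $\eps$ of the viscosity, in every dimension and beyond the formation of shocks. In periodic media the $L^1$ error is of order $\sqrt\eps$ for $BV$ data, well prepared or not, and the estimate is sharp in every such medium. For incompressible random fluxes with a finite range of dependence we obtain the same rate up to a logarithm. No convexity is assumed. The proof compares the oscillating solution with an ordered system of follow-the-leader particles which move along the axis of the values of the solution.
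\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the viscous scalar conservation law
\begin{equation}\label{eq:eps}
\partial_t u^\eps+\dv\bigl[A(t/\eps,x/\eps,u^\eps)\bigr]=\eps\Delta u^\eps,
\qquad t>0,\ x\in\R^d,
\end{equation}
with initial data in $L^1\cap L^\infty$. A model case is congested transport in a rapidly varying field, $A(t,x,u)=U(t,x)\,u(1-u)$. We write $z=(t,x)$. The operators $\nabla,\dv,\Delta$ act on $x$, the operators $D,\Dv$ act on $z$, and $\norm{\cdot}_p$ is the norm of $L^p(\R^d)$. The rescaled function $u(z)=u^\eps(\eps z)$ solves
\begin{equation}\label{eq:micro}
\partial_t u+\dv\bigl[A(z,u)\bigr]=\Delta u .
\end{equation}
For small $\eps$ one expects $u^\eps(z)$ to be close to $v(z/\eps,\bar u(z))$. Here $v(\cdot,\xi)$ is the equilibrium of \eqref{eq:micro} with mean $\xi$, and $\bar u$ solves an effective equation
\begin{equation}\label{eq:effective}
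\partial_t\bar u+\dv f(\bar u)=0 .
\end{equation}

For periodic fluxes independent of time, this was proved by Dalibard in \cite{Da1} for well prepared data and in \cite{Da2} for ill prepared data; a kinetic proof is in \cite{Da3}. The inviscid problem with an incompressible field goes back to \cite{E}. These works identify weak limits and give no rate. For viscous Hamilton--Jacobi equations the optimal rate $\sqrt\eps$ was found in \cite{QSTY}, and the quadratic case is treated in \cite{LTY}. When $d=1$, results of that kind concern a primitive of $u^\eps$; when $d\ge2$, there is no Hamilton--Jacobi formulation of \eqref{eq:eps}. If $A$ does not depend on $z$, the rate $\sqrt\eps$ is classical \cite{Ku,BP}, but its proof uses a uniform $BV$ bound, which fails for \eqref{eq:eps}. To our knowledge, no rate valid after the formation of shocks was known for oscillating nonlinear fluxes in dimension $d\ge2$. We settle this question for periodic media, and up to a logarithm for incompressible random media.

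Equation \eqref{eq:effective} is understood in the sense of \cite{Kr}. We will need to allow a source.

\begin{definition}[Entropy solution]\label{def:entropy}
Let $f\in C^1(\R;\R^d)$ have bounded derivative, and let $F(t)$ be bounded in $L^1\cap L^\infty$ locally in time. A function $w\in C([0,\infty);L^1)$, bounded locally in time, is an \emph{entropy solution} of $\partial_tw+\dv f(w)=F$ if
\begin{equation}\label{eq:kruzkov}
\int\Bigl\{|w-k|\,\partial_t\phi+\sign(w-k)\bigl[(f(w)-f(k))\cdot\nabla\phi+F\phi\bigr]\Bigr\}\dd z\ge0
\end{equation}
for all $k\in\R$ and all $0\le\phi\in C_c^\infty((0,\infty)\times\R^d)$.
\end{definition}

We use the following classical facts \cite{Kr,Cr}. Each datum in $L^1\cap L^\infty$ has a unique entropy solution, and $\norm{w(t)}_\infty\le\norm{w(0)}_\infty+\int_0^t\norm F_\infty$. Two solutions with sources $F,\tilde F$ satisfy
\begin{equation}\label{eq:contraction}
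\norm{(w-\tilde w)_+(t)}_1\le\norm{(w-\tilde w)_+(0)}_1+\int_0^t\!\!\int\kappa\,(F-\tilde F)\dd x\dd t',
\end{equation}
for some $\kappa$ with $\ind_{\{w>\tilde w\}}\le\kappa\le\ind_{\{w\ge\tilde w\}}$. When $F=0$, mass is conserved, the speed of propagation is at most the maximum of $|f'|$ on the range of the datum, and
\begin{equation}\label{eq:translations}
\norm{w(t',\cdot+y)-w(t)}_1\le\bigl(|y|+\norm{f'}_{L^\infty}|t-t'|\bigr)\TV(w(0)).
\end{equation}

\subsection{Deterministic particle scheme}\label{sec:scheme}

Our construction resembles the scheme of Radici and Stra \cite{RS}, which builds on \cite{DFR,DFFR}. There, a density on the line is represented by ordered particles, and is proportional to the inverse of their distance. Each particle moves with a given field multiplied by a congestion factor, evaluated \emph{downwind}, that is, in the gap towards which the field points. This rule keeps the particles apart and gives a sign to the main terms of a discrete entropy inequality. The inequality is then turned into an error estimate by a stability theorem; see also \cite{MRS}.

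We use particles as objects of comparison rather than as a numerical method. Over each point $x\in\R^d$ we place particles
\[
\dots\le w_{j-1}(t,x)\le w_j(t,x)\le w_{j+1}(t,x)\le\dots,\qquad j\in\Z,
\]
on the axis of the parameter $\xi$. Their coupling can be written in the above terms, with the inverse of the density as congestion factor. By the downwind rule, the field $+1$ then produces the velocity $w_{j+1}-w_j$, and the field $-1$ produces $w_{j-1}-w_j$. We add the two contributions, as in \cite{DFFR}, and transport each particle in $x$ by the effective equation:
\begin{equation}\label{eq:ftl}\tag{FTL}
\partial_tw_j+\dv f(w_j)=\cK w_j,\qquad \cK w_j:=(w_{j+1}-w_j)+(w_{j-1}-w_j).
\end{equation}

It remains to choose the initial positions. Let $\bar u_0\in L^1\cap L^\infty\cap BV$ be nonzero. Given a final time $T>0$ and a spacing $r\ge4$, set
\[
\sV=\TV(\bar u_0),\qquad \ell=r^2+r\sqrt T,\qquad \gamma=r/\ell,
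\]
and let $\omega$ be the probability density on $\R^d$ proportional to $e^{-|x|/\ell}$. We prescribe
\begin{equation}\label{eq:initial}
w_j(0)=W_j,\qquad
W_a=\bar u_0*\omega+G\sinh(\gamma a)\quad(a\in\R),\qquad
G=\ell\,|\nabla\bar u_0|*\omega>0,
\end{equation}
where $|\nabla\bar u_0|$ is the variation measure. We will see that the graphs of consecutive particles stay at a horizontal distance of order at least $r$.

The reason for this construction is as follows. Define $P$ by $u(z)=v(z,P(z))$. Adding the entropy inequalities of $u$ and of the $w_j$ leaves a remainder proportional to the oscillation of $P$ on unit cells, and this has to be paid for by dissipation. Where $P$ crosses a particle, the viscosity dissipates the entropy relative to that particle. Where $P$ lies between two consecutive particles, each of them is pulled towards the other, which dissipates an amount proportional to their distance. The two effects together control the oscillation. The price is that \eqref{eq:ftl} mixes about $\sqrt T$ particles in time $T$, and this produces the rate.

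Several ingredients have precedents. Ordered families of solutions at a controlled horizontal distance underlie Brenier's level set formulation \cite{Br}. Systems like \eqref{eq:ftl} are studied in \cite{HN,HR}. Entropies adapted to equilibria are taken from \cite{AP,Da1}, doubling of variables at a fixed scale from \cite{Ku}, and skew-symmetric potentials from linear homogenization \cite{JKO}. Lemma~\ref{lem:oscillation} is a variant of De Giorgi's intermediate value argument \cite{DG}.

\subsection{Main results}

The hypotheses (A1)--(A3) are listed in Assumptions~\ref{as} below. Throughout, $C$ and $c$ are positive constants depending only on $d$ and on the constant $L$ appearing there. We let $\bar u$ be the entropy solution of \eqref{eq:effective} with datum $\bar u_0\in L^1\cap L^\infty\cap BV$, and we measure the error by
\[
\Err^\eps(t)=\norm{u^\eps(t)-v(t/\eps,\cdot/\eps,\bar u(t))}_1 .
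\]

\begin{theorem}[Periodic media]\label{thm:periodic}
Let $A$ satisfy {\rm(A1)} and be $\Z^{1+d}$-periodic in $z$. For each $\xi\in\R$, equation \eqref{eq:micro} has a unique bounded periodic solution $v(\cdot,\xi)$ with mean $\xi$. Let $f(\xi)$ be the mean of $A(\cdot,v(\cdot,\xi))$.
\begin{itemize}
\item[(i)] If $u^\eps(0)=v(0,\cdot/\eps,\bar u_0)$, then for all $t\ge0$
\[
\Err^\eps(t)\le C\TV(\bar u_0)\bigl(\sqrt{\eps t}+\eps\bigr).
\]
\item[(ii)] Let $u^\eps(0)=u_0^\eps\in L^1\cap L^\infty$ be arbitrary. Let $\langle u_0^\eps\rangle_\eps$ be its average on each cell of the grid $\eps\Z^d$, and let $V_\eps=\eps^{-1}\sum_{i=1}^d\norm{u_0^\eps(\cdot+\eps\mathbf e_i)-u_0^\eps}_1$. Then for all $t\ge\eps$
\[
\Err^\eps(t)\le CV_\eps\sqrt{\eps t}+C\norm{u_0^\eps}_1e^{-c\sqrt{t/\eps}}+C\norm{\langle u_0^\eps\rangle_\eps-\bar u_0}_1 .
\]
\end{itemize}
\end{theorem}

For the datum $u_0^\eps=\bar u_0$, the quantity $V_\eps$ is bounded and the last term is $O(\eps)$. The same holds for $u_0^\eps(x)=u_0(x,x/\eps)$, if $u_0$ is bounded, Lipschitz and compactly supported in the first variable, periodic in the second, and has mean $\bar u_0$. In both cases $\Err^\eps(t)=O(\sqrt\eps)$ at every fixed $t>0$.

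\begin{theorem}[Random media]\label{thm:random}
Let $d\ge2$ and let $A$ be a random flux satisfying {\rm(A1)} with a deterministic $L$. Assume that $\dv_xA(z,\xi)=0$, and that $f(\xi)=\mathbb EA(z,\xi)$ does not depend on $z$. Assume also that, for each $t$ and $\xi$, the restrictions of $\partial_uA(t,\cdot,\xi)$ to two sets at distance larger than $1$ are independent. Set $v(z,\xi)=\xi$. If $u^\eps(0)=\bar u_0$, then for all $t\ge2\eps$
\[
\mathbb E\norm{u^\eps(t)-\bar u(t)}_1\le C\TV(\bar u_0)\sqrt{\eps t}\times
\begin{cases}\log(t/\eps),&d=2,\\ \sqrt{\log(t/\eps)},&d\ge3.\end{cases}
\]
\end{theorem}

\begin{theorem}[Optimality]\label{thm:optimal}
Consider any medium as in Theorem~\ref{thm:periodic}, or any realization of a medium as in Theorem~\ref{thm:random}. For all $\eps,t>0$ there is a nonzero $\bar u_0\in L^1\cap L^\infty\cap BV$ such that the solution with $u^\eps(0)=v(0,\cdot/\eps,\bar u_0)$ satisfies
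\[
\Err^\eps(t)\ge c\TV(\bar u_0)\sqrt{\eps t}.
\]
\end{theorem}

Both upper bounds follow from one deterministic estimate, which needs neither periodicity nor stationarity. We state it for \eqref{eq:micro}.

\begin{theorem}[Stability]\label{thm:stability}
Assume {\rm(A1)--(A3)}, and let $u$ solve \eqref{eq:micro} with datum $u_0\in L^1\cap L^\infty$. For every $T>0$,
\begin{multline}\label{eq:stability}
\norm{u(T)-v(T,\cdot,\bar u(T))}_1\le C\norm{u_0-v(0,\cdot,\bar u_0)}_1
+C\TV(\bar u_0)\bigl(\sigma\sqrt T+\sigma^2\bigr)\\
+C\int_0^T\!\!\iint|e|\,\hat g\dd\xi\dd x\dd t .
\end{multline}
The weight $\hat g(t,x,\xi)\ge0$ depends only on $d,L,f,\bar u_0,\sigma,T$, and $\iint\hat g\dd\xi\dd x\le\TV(\bar u_0)$ for each $t$.
\end{theorem}

\begin{assumptions}\label{as}
There is a constant $L\ge1$ such that the following hold.
\begin{itemize}
\item[(A1)] $A\in C^3(\R^{1+d}\times\R;\R^d)$ is bounded by $L$ together with its derivatives up to order three, and $A(z,0)=0$.
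\item[(A2)] There are classical solutions $v_\xi=v(\cdot,\xi)$, $\xi\in\R$, of \eqref{eq:micro} on $\R^{1+d}$, with $v_0=0$, such that $\mu=\partial_\xi v$ and $\nabla\mu$ exist, are continuous, and satisfy
\[
L^{-1}\le\mu\le L,\qquad|\nabla\mu|\le L .
\]
\item[(A3)] $f\in C^1(\R;\R^d)$ and $|f'|\le L$. The space-time vector fields
\[
B(z,\xi)=\bigl(\mu,\ \mu\,\partial_uA(z,v)-\nabla\mu\bigr),\qquad\bar B(\xi)=\bigl(1,f'(\xi)\bigr)
\]
satisfy, for each $\xi$ and in the sense of distributions,
\[
B-\bar B=\Dv\Sigma+e,\qquad(\Dv\Sigma)_i=\sum_{j=0}^d\partial_j\Sigma_{ij}.
\]
Here $e(z,\xi)$ is bounded and measurable, and $\Sigma(z,\xi)$ is a measurable skew-symmetric matrix whose entries are bounded by a constant $\sigma\ge1$.
\end{itemize}
\end{assumptions}

\begin{remark}
The global bounds in (A1) are a normalization. A solution lying between two bounded equilibria does not see a modification of $A$ for large $|u|$. For $A=U(z)u(1-u)$, with $U$ smooth and periodic and possibly compressible, the equilibria $0$ and $1$ can be used.
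\end{remark}

Compared with \cite{Da1,Da2,Da3}, Theorem~\ref{thm:periodic} is quantitative, global in space, holds at each time, and allows the medium to depend on time. In periodic media, translations by the lattice give a partial substitute for a $BV$ bound, which we use only for the initial layer. In the setting of Theorems~\ref{thm:random} and~\ref{thm:stability} there is no such substitute.

\subsection{Outline of the article}

In Section~\ref{sec:apriori} we prove the a priori estimates on the particles and a local bound on the oscillation of $P$. In Section~\ref{sec:stability} we derive an approximate entropy inequality, absorb its remainder, and prove Theorem~\ref{thm:stability}. In Section~\ref{sec:media} we verify (A2) and (A3) for periodic and random media. Section~\ref{sec:examples} contains the proof of Theorem~\ref{thm:optimal} and two examples.

\subsection{Future perspectives}

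We do not treat general compressible random fluxes, for which the uniform bounds on $\mu$ in (A2) are not expected to hold. We also do not know the best powers of the logarithm in Theorem~\ref{thm:random}. Another direction is to add a slowly varying non-local field as in \cite{RS}. The effective flux would then depend on $x$, and the proof of Proposition~\ref{prop:gap} would have to be changed.

\section{Theoretical analysis}

In Sections~\ref{sec:apriori} and~\ref{sec:stability} we assume (A1)--(A3) and use the notation of Section~\ref{sec:scheme}. The spacing $r\ge4$ is chosen only at the end; the constants $C,c$ do not depend on $r$, $T$ or $\sigma$.

\subsection{A priori estimates}\label{sec:apriori}

We give the particles the weights $p_j=e^{-2\gamma|j|}$, with total $\Pi=\sum_jp_j$. Directly from the definitions,
\begin{equation}\label{eq:weights}
\gamma\le\frac1r,\quad\gamma^2(T+4r)\le2,\quad p_{j\pm1}\le2p_j,\quad
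\cK p_j\le8\gamma^2p_j,\quad\sum_jp_je^{\gamma|j|}\le2\Pi .
\end{equation}
A sequence $(w_j)$ is called \emph{admissible} if $\sum_jp_j\norm{w_j(t)}_1+\sup_jp_j\norm{w_j(t)}_\infty$ is locally bounded in $t$. This property is invariant under shifts of the index.

\begin{lemma}[Comparison]\label{lem:comparison}
Problem \eqref{eq:ftl}--\eqref{eq:initial} has a unique admissible entropy solution. Moreover, let $w,\tilde w$ be admissible entropy solutions of \eqref{eq:ftl} with additional sources $F_j\le\tilde F_j$. Then
\begin{equation}\label{eq:comparison}
\sum_jp_j\norm{(w_j-\tilde w_j)_+(t)}_1\le e^{8\gamma^2t}\sum_jp_j\norm{(w_j-\tilde w_j)_+(0)}_1 .
\end{equation}
\end{lemma}

\begin{proof}
The datum is admissible, and $\cK$ is bounded for both weighted norms. Solve each scalar equation with the right hand side computed on the previous iterate. By the $L^\infty$ bound and \eqref{eq:contraction}, these Picard iterates stay bounded in the second norm and converge in the first, on every bounded time interval. The limit is an entropy solution.

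For \eqref{eq:comparison}, let $y_j=w_j-\tilde w_j$ and let $\kappa_j$ be as in \eqref{eq:contraction}. Then
\[
\kappa_j\cK y_j\le(y_{j+1})_++(y_{j-1})_+-2(y_j)_+ .
\]
Multiply \eqref{eq:contraction} by $p_j$, sum by parts, and use \eqref{eq:weights} and Gronwall's lemma. Uniqueness follows.
\end{proof}

From now on $(w_j)$ denotes this solution. The next result plays the role of the minimal distance between particles in \cite{RS}.

\begin{proposition}[Minimal distance]\label{prop:gap}
Let $\lambda=2L+2$. For almost all $z,z'\in(0,\infty)\times\R^d$ we have $w_j(z)\le w_{j+1}(z)$ for all $j$, $w_j(z)\to\pm\infty$ as $j\to\pm\infty$, and, for all $j\in\Z$ and $n\in\mathbb N$,
\begin{equation}\label{eq:gap}
w_j(z)\le w_{j+n}(z')\qquad\text{if }\ \lambda|t-t'|+2|x-x'|\le nr .
\end{equation}
\end{proposition}

\begin{proof}
The order follows from \eqref{eq:comparison} applied to $(w_j)$ and $(w_{j+1})$.

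We have $|\nabla(\bar u_0*\omega)|\le G/\ell$ and, since $|\nabla\omega|\le\omega/\ell$, also $|\nabla G|\le G/\ell$. As $\partial_aW_a=\gamma G\cosh(\gamma a)$, we obtain
\begin{equation}\label{eq:cone}
|\nabla W_a|\le\frac2r\,\partial_aW_a,\qquad
|W_{a+1}-2W_a+W_{a-1}|\le2\gamma^2G\cosh(\gamma a)\le\frac2r\,\partial_aW_a .
\end{equation}
Hence $(W_{j+\lambda t/r})_j$ is a locally Lipschitz supersolution of \eqref{eq:ftl} and $(W_{j-\lambda t/r})_j$ is a subsolution. By Lemma~\ref{lem:comparison},
\[
W_{j-\lambda t/r}\le w_j(t)\le W_{j+\lambda t/r},
\]
which gives the limits as $j\to\pm\infty$.

The first inequality in \eqref{eq:cone} implies that $W_a(x)\le W_{a'}(x')$ whenever $a'-a\ge2|x-x'|/r$. Therefore, if $\tau\ge0$ and $\lambda\tau+2|y|\le nr$,
\[
w_{j-n}(0,x)\le w_j(\tau,x+y)\le w_{j+n}(0,x).
\]
System \eqref{eq:ftl} is invariant under translations in $t$, $x$ and $j$. By Lemma~\ref{lem:comparison}, it follows that $w_{j-n}(t,x)\le w_j(t+\tau,x+y)\le w_{j+n}(t,x)$ for all $t$ and almost all $x$. Fubini's theorem gives \eqref{eq:gap}.
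\end{proof}

We associate with the particles two functions which are piecewise constant in $\xi$:
\[
g(z,\xi)=\sum_jp_j\ind_{[w_j(z),w_{j+1}(z))}(\xi),\qquad
N(z,\xi)=\sum_jp_j\sign(w_j(z)-\xi).
\]

\begin{proposition}[Uniform bounds]\label{prop:bounds}
For $0\le t\le T+4r$,
\begin{gather}
\sum_jp_j\norm{w_j(t)-\bar u(t)}_1\le C\,\Pi\,\ell\,\sV,\label{eq:close}\\
\iint g(t,x,\xi)\dd\xi\dd x\le C\,\Pi\,r\,\sV.\label{eq:gmass}
\end{gather}
Moreover, for almost all $z,z',\xi$ with $|z-z'|_\infty\le5r$,
\begin{equation}\label{eq:slow}
g(z',\xi)+|N(z',\xi)-N(z,\xi)|\le Cg(z,\xi).
\end{equation}
\end{proposition}

\begin{proof}
We have $\norm G_1=\ell\sV$ and $\norm{\bar u_0*\omega-\bar u_0}_1\le C\ell\sV$. Hence
\[
\norm{W_j-\bar u_0}_1\le C\ell\sV e^{\gamma|j|},\qquad\norm{W_{j+1}-W_j}_1\le Cr\sV e^{\gamma|j|}.
\]
The constant sequence $(\bar u)_j$ and the shifted sequence $(w_{j+1})_j$ solve \eqref{eq:ftl}, and the left hand side of \eqref{eq:gmass} equals $\sum_jp_j\norm{w_{j+1}(t)-w_j(t)}_1$. So \eqref{eq:close} and \eqref{eq:gmass} follow from \eqref{eq:comparison} and \eqref{eq:weights}.

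Let $\iota$ and $\iota'$ be the indices of the gaps containing $\xi$ at $z$ and at $z'$. By \eqref{eq:gap}, $|\iota-\iota'|\le C$. Now $g(z,\xi)=p_\iota$, $g(z',\xi)=p_{\iota'}$, and $|N(z',\xi)-N(z,\xi)|$ is twice a sum of $|\iota-\iota'|$ weights with indices between $\iota$ and $\iota'$. Since $p_{j\pm1}\le2p_j$, we get \eqref{eq:slow}.
\end{proof}

We turn to the solution $u$ of \eqref{eq:micro}. By standard parabolic theory \cite{LSU}, it belongs to $C([0,\infty);L^1)$ and is classical for $t>0$. By Kato's inequality, for each $k\in\R$ there is a measure $m_k\ge0$ such that
\begin{equation}\label{eq:kato}
\partial_t(u-v_k)_++\dv\bigl[\ind_{\{u>v_k\}}\bigl(A(z,u)-A(z,v_k)\bigr)\bigr]-\Delta(u-v_k)_+=-m_k .
\end{equation}
The map $k\mapsto m_k$ is weakly continuous, by \eqref{eq:kato} itself. The same identity holds for any two solutions, and gives comparison and $L^1$ contraction. In particular $u$ is bounded. We define $P$ and $s$ by
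\[
u(z)=v(z,P(z)),\qquad s(z,\xi)=\sign(P(z)-\xi),
\]
and note that
\begin{equation}\label{eq:equiv}
L^{-1}|P-k|\le|u-v_k|\le L|P-k|.
\end{equation}
Let $Q_\rho(z)=z+(-\rho,\rho)^{1+d}$. We measure the local oscillation of $P$ at the level $\xi$ by
\[
\Omega(z_0,\xi)=\int_{Q_1(z_0)}\int_{Q_1(z_0)}|s(z_1,\xi)-s(z_2,\xi)|\dd z_1\dd z_2 .
\]
The following lemma bounds the oscillation across a gap by the dissipation at its two endpoints and by the volume occupied by intermediate values.

\begin{lemma}[Oscillation between two particles]\label{lem:oscillation}
Let $t_0>2$, $Q_2=Q_2(z_0)$ and $k<k'$. Then
\[
\int_k^{k'}\Omega(z_0,\xi)\dd\xi\le C\Bigl[m_k(Q_2)+m_{k'}(Q_2)+(k'-k)\,\bigl|Q_2\cap\{k<P<k'\}\bigr|\Bigr].
\]
\end{lemma}

\begin{proof}
Set $\delta=k'-k$ and $Z=Q_2\cap\{k<P<k'\}$, and call $X$ the quantity in square brackets. Let
\[
h=v_{k'}-v_k,\qquad a=A(z,v_{k'})-A(z,v_k),\qquad J=a-\nabla h .
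\]
Then $c\delta\le h\le C\delta$, $|J|\le C\delta$ and $\partial_th+\dv J=0$. Let $\hat u=\max\{v_k,\min\{u,v_{k'}\}\}$ and
\[
\vartheta=\frac{\hat u-v_k}h\in[0,1],\qquad E=A(z,\hat u)-A(z,v_k)-\vartheta a .
\]
The function $\vartheta$ is locally Lipschitz, and $|E|\le C\delta$. On $Q_2\setminus Z$ we have $\vartheta\in\{0,1\}$, $E=0$, and $\nabla\vartheta=0$ almost everywhere. Subtracting \eqref{eq:kato} at the levels $k$ and $k'$ gives
\begin{equation}\label{eq:theta}
\partial_t(h\vartheta)+\dv\bigl(J\vartheta-h\nabla\vartheta+E\bigr)=m_{k'}-m_k .
\end{equation}

\emph{Oscillation in space.} Let $\chi\in C_c^\infty(Q_2;[0,1])$ be a standard cutoff equal to $1$ on $Q_1=Q_1(z_0)$. We test \eqref{eq:theta} with the Lipschitz function $(1-2\vartheta)\chi^2$. Since $\Dv(h,J)=0$, the transport terms give
\[
\int\chi^2\,(h,J)\cdot D[\vartheta(1-\vartheta)]=-\int\vartheta(1-\vartheta)\,(h,J)\cdot D\chi^2,
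\]
which is bounded by $C\delta|Z|$. The remaining terms on the left give
\[
-2\int(h\nabla\vartheta-E)\cdot\nabla\vartheta\,\chi^2+\int(1-2\vartheta)(h\nabla\vartheta-E)\cdot\nabla\chi^2 .
\]
Therefore
\[
2\int h|\nabla\vartheta|^2\chi^2\le CX+C\delta\int_Z|\nabla\vartheta|\chi\le CX+\int h|\nabla\vartheta|^2\chi^2 .
\]
As $|\nabla\vartheta|\le|\nabla\vartheta|^2+\ind_Z$ almost everywhere in $Q_2$, we conclude that
\begin{equation}\label{eq:space}
\delta\int_{Q_1}|\nabla\vartheta|\dd z\le CX .
\end{equation}

\emph{Oscillation in time.} Let $I=x_0+(-1,1)^d$, and fix a standard bump $0\le\beta\in C_c^\infty(I)$ with integral one. Put
\[
H(t)=\int h\beta\dd x\ge c\delta,\qquad\bar\vartheta(t)=\frac1{H(t)}\int h\vartheta\beta\dd x .
\]
Since $h\beta/H\le C$, Poincar\'e's inequality gives
\begin{equation}\label{eq:poincare}
\int_I|\vartheta-\bar\vartheta|\dd x\le C\int_I|\nabla\vartheta|\dd x .
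\end{equation}
By \eqref{eq:theta} and $H'=\int J\cdot\nabla\beta\dd x$ we have, as measures in $t$,
\[
H\bar\vartheta'=\int\bigl[J(\vartheta-\bar\vartheta)-h\nabla\vartheta+E\bigr]\cdot\nabla\beta\dd x+\int\beta\dd(m_{k'}-m_k).
\]
By \eqref{eq:space} and \eqref{eq:poincare}, the variation of $\bar\vartheta$ on $(t_0-1,t_0+1)$ is at most $CX/\delta$. Using \eqref{eq:space} and \eqref{eq:poincare} once more,
\[
\delta\int_{Q_1}\int_{Q_1}|\vartheta(z_1)-\vartheta(z_2)|\dd z_1\dd z_2\le CX .
\]
Finally, for every $\xi\in(k,k')$ we have $s(\cdot,\xi)=2\vartheta-1$ on $Q_2\setminus Z$. Hence $\Omega(z_0,\xi)\le CX/\delta+C|Z|$, and we integrate in $\xi$.
\end{proof}

\subsection{Stability and convergence to the entropy solution}\label{sec:stability}

Fix a smooth probability density $\eta_1$ on $\R^{1+d}$, supported in $(-4,0)\times(-2,2)^d$ and positive on $[-3,-1]\times[-1,1]^d$. Let $\eta(z)=r^{-1-d}\eta_1(z/r)$. If $t\ge0$, then $\eta(z-z')$ vanishes unless $0<t'<t+4r$. We compare $u$ with the particles through
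\[
\cE(t)=\sum_jp_j\iint\bigl|u(z)-v(z,w_j(z'))\bigr|\,\eta(z-z')\dd z'\dd x,\qquad z=(t,x).
\]
For $\tau\in(0,T]$ let $S_\tau=(0,\tau)\times\R^d$. The dissipations due to the viscosity and to the motion of the particles are
\begin{align*}
\cD_\tau&=\sum_jp_j\int\Bigl[\int_{S_\tau}\eta(z-z')\dd m_{w_j(z')}(z)\Bigr]\dd z',\\
\cG_\tau&=\sum_jp_j\int_{S_\tau}\!\int(w_{j+1}-w_j)(z')\,\ind_{\{w_j(z')<P(z)<w_{j+1}(z')\}}\,\eta(z-z')\dd z'\dd z .
\end{align*}
The remainder is
\[
\cR_\tau=-\frac12\int_{S_\tau}\!\int s\,\cM\psi\dd\xi\dd z,
\]
where
\[
\psi(z,\xi)=\int N(z',\xi)\,\eta(z-z')\dd z',\qquad
\cM\phi=(B-\bar B)\cdot D\phi+\dv(\mu\nabla\phi).
\]
The derivatives of $\eta$ have zero integral, so we may subtract $N(z,\xi)$ when differentiating $\psi$. Then \eqref{eq:slow} gives, almost everywhere,
\begin{equation}\label{eq:psi}
|D\psi|+|D^2\psi|+|\cM\psi|\le\frac Cr\,g .
\end{equation}
In particular $\cR_\tau$ is finite, by \eqref{eq:gmass}.

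Theorem~\ref{thm:stability} rests on two statements. The first is an approximate entropy inequality; the second shows that its remainder is controlled by the dissipation.

\begin{proposition}\label{prop:entropy}
For every $\tau\in(0,T]$,
\[
\cE(\tau)+2\cD_\tau+\cG_\tau\le\cE(0)+8L\gamma^2\int_0^\tau\cE(t)\dd t+\cR_\tau .
\]
\end{proposition}

\begin{proposition}\label{prop:remainder}
There is $C_0=C_0(d,L)\ge4$ such that for every $\tau\in(0,T]$
\[
|\cR_\tau|\le\frac{C_0\sigma}r\,(\cD_\tau+\cG_\tau)+C\sigma\Pi\sV+\frac Cr\int_{S_\tau}\!\int|e|\,g\dd\xi\dd z .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Write $[a,b]$ for the interval between $a$ and $b$, in either order. We have
\[
|u-v_k|=\int_{[P,k]}\mu\dd\xi,\qquad
\sign(u-v_k)\bigl(A(z,u)-A(z,v_k)\bigr)=\int_{[P,k]}\mu\,\partial_uA(z,v)\dd\xi .
\]
Since $|y|=2y_+-y$, identity \eqref{eq:kato} implies, for all $\phi\in C_c^\infty(\R^{1+d})$,
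\[
\Bigl[\int|u-v_k|\phi\dd x\Bigr]_{t=0}^{t=\tau}+2\int_{S_\tau}\phi\dd m_k
=\int_{S_\tau}\int_{[P,k]}\bigl[B\cdot D\phi+\dv(\mu\nabla\phi)\bigr]\dd\xi\dd z .
\]
Take $k=w_j(z')$ and $\phi=\eta(\cdot-z')$, integrate in $z'$, and sum with the weights $p_j$. The left hand side becomes $\cE(\tau)-\cE(0)+2\cD_\tau$.

Next, for fixed $z\in S_\tau$, use \eqref{eq:kruzkov} for $w_j$ with $k=P(z)$ and the test function $z'\mapsto\eta(z-z')$:
\[
0\le\int\Bigl\{-\int_{[P(z),w_j(z')]}\bar B(\xi)\cdot D\eta(z-z')\dd\xi
+\sign\bigl(w_j(z')-P(z)\bigr)\,\cK w_j(z')\,\eta(z-z')\Bigr\}\dd z' .
\]
Integrate in $z$, sum with the weights $p_j$, and add to the previous identity. All integrals converge absolutely, because $(w_j)$ is admissible and $\norm{P(t)}_1$ is bounded. We obtain
\[
\cE(\tau)-\cE(0)+2\cD_\tau\le\mathrm I+\mathrm{II},
\]
where, with $y_j=w_j(z')-P(z)$,
\begin{align*}
\mathrm I&=\sum_jp_j\int_{S_\tau}\!\iint\ind_{[P(z),w_j(z')]}(\xi)\;\cM[\eta(\cdot-z')](z,\xi)\dd z'\dd\xi\dd z,\\
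\mathrm{II}&=\int_{S_\tau}\!\int\sum_jp_j\sign(y_j)\,\cK y_j\;\eta(z-z')\dd z'\dd z .
\end{align*}

For almost every $\xi$ we have $\ind_{[P,w_j]}(\xi)=\frac12\bigl(1-s\sign(w_j-\xi)\bigr)$. Since $\int\cM[\eta(\cdot-z')]\dd z'=\cM1=0$, it follows that $\mathrm I=\cR_\tau$.

For $\mathrm{II}$ we use the identity
\[
\sign(y_j)\cK y_j=\cK|y|_j-\bigl(|y_{j+1}|-\sign(y_j)y_{j+1}\bigr)-\bigl(|y_{j-1}|-\sign(y_j)y_{j-1}\bigr).
\]
Both brackets are nonnegative. If $y_j<0<y_{j+1}$, the first bracket with index $j$ equals $2y_{j+1}$, and the second bracket with index $j+1$ equals $-2y_j$. Summing by parts and using \eqref{eq:weights},
\[
\sum_jp_j\sign(y_j)\cK y_j\le8\gamma^2\sum_jp_j|y_j|-\sum_jp_j(y_{j+1}-y_j)\ind_{\{y_j<0<y_{j+1}\}} .
\]
By \eqref{eq:equiv}, $\mathrm{II}\le8L\gamma^2\int_0^\tau\cE-\cG_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:remainder}]
\emph{Step 1: reduction to the oscillation.}
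Let $\theta(t)\in[0,1]$ be smooth, equal to $1$ on $[4,\tau-4]$ and to $0$ outside $[3,\tau-3]$, with $|\theta'|\le2$. If $\tau\le8$, take $\theta=0$. Let $\varphi$ be a standard mollifier supported in $Q_{1/2}(0)$, and set $\zeta=\theta\,(s*\varphi)$, with convolution in $z$. Then
\begin{equation}\label{eq:zeta}
|s-\zeta|+|D\zeta|\le C\ind_{\{\theta\ne1\}}+C\theta(t)\int_{Q_{1/2}(z)}|s(z_1,\xi)-s(z,\xi)|\dd z_1 .
\end{equation}
For almost every $\xi$ the function $g(\cdot,\xi)$ is integrable on $S_\tau$, so \eqref{eq:psi} allows us to integrate by parts. Using (A3), and $\sum_{i,j}\Sigma_{ij}\partial_i\partial_j\psi=0$, we find
\[
\int_{S_\tau}s\,\cM\psi=\int_{S_\tau}(s-\zeta)\cM\psi
-\int_{S_\tau}\Bigl(\sum_{i,j}\Sigma_{ij}\,\partial_j\zeta\,\partial_i\psi+\mu\nabla\zeta\cdot\nabla\psi\Bigr)
+\int_{S_\tau}\zeta\,e\cdot D\psi .
\]
By \eqref{eq:psi},
\[
|\cR_\tau|\le\frac{C\sigma}r\int_{S_\tau}\!\int g\,\bigl(|s-\zeta|+|D\zeta|\bigr)\dd\xi\dd z+\frac Cr\int_{S_\tau}\!\int|e|\,g\dd\xi\dd z .
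\]
We insert \eqref{eq:zeta}. The set $\{\theta\ne1\}\cap(0,\tau)$ has length at most $8$, so by \eqref{eq:gmass} the first term of \eqref{eq:zeta} contributes at most $C\sigma\Pi\sV$. In the second term we average over $z_0\in Q_{1/2}(z)$. For such points $Q_{1/2}(z)\subset Q_1(z_0)$, and $g(z,\xi)\le Cg(z_0,\xi)$ by \eqref{eq:slow}. Its contribution is therefore at most $C\sigma r^{-1}\mathcal O$, where
\[
\mathcal O=\int_{\{2<t_0<\tau-2\}}\int g(z_0,\xi)\,\Omega(z_0,\xi)\dd\xi\dd z_0 .
\]

\emph{Step 2: $\mathcal O\le C(\cD_\tau+\cG_\tau)$.}
Fix $z_0$ with $2<t_0<\tau-2$, and consider the cube of volume $r^{1+d}$
\[
R(z_0)=z_0+[\tfrac32r,\tfrac52r]\times[-\tfrac r2,\tfrac r2]^d .
\]
For almost all $z_0$ and $z'\in R(z_0)$ we have $g(z_0,\cdot)\le Cg(z',\cdot)$, by \eqref{eq:slow}. Apply Lemma~\ref{lem:oscillation} to each gap $(w_j(z'),w_{j+1}(z'))$, and use $p_j\le2p_{j+1}$ for the upper endpoints. This gives
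\begin{multline*}
\int g(z_0,\xi)\Omega(z_0,\xi)\dd\xi\le C\sum_jp_j\int_{w_j(z')}^{w_{j+1}(z')}\Omega(z_0,\xi)\dd\xi\\
\le C\sum_jp_j\Bigl[m_{w_j(z')}(Q_2(z_0))+(w_{j+1}-w_j)(z')\,\bigl|Q_2(z_0)\cap\{w_j(z')<P<w_{j+1}(z')\}\bigr|\Bigr].
\end{multline*}
Average over $z'\in R(z_0)$. Since $r\ge4$, we have $r^{-1-d}\le C\eta(z-z')$ whenever $z\in Q_2(z_0)$ and $z'\in R(z_0)$. Finally integrate in $z_0$. Each $Q_2(z_0)$ is contained in $S_\tau$, and $\int\ind_{Q_2(z_0)}(z)\dd z_0\le4^{1+d}$. We obtain $\mathcal O\le C(\cD_\tau+\cG_\tau)$, as claimed.
\end{proof}

We can now combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
If $\bar u_0=0$, the statement follows from the $L^1$ contraction. Otherwise choose $r=C_0\sigma$. By Proposition~\ref{prop:entropy}, $\cD_\tau$ and $\cG_\tau$ are finite, and they absorb the first term of Proposition~\ref{prop:remainder}. Since $\gamma^2T\le1$, Gronwall's lemma yields
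\begin{equation}\label{eq:gronwall}
\cE(T)\le C\Bigl(\cE(0)+\sigma\Pi\sV+\frac1r\int_{S_T}\!\int|e|\,g\dd\xi\dd z\Bigr).
\end{equation}
For $t\in[0,T]$, by (A2), \eqref{eq:close} and \eqref{eq:translations},
\[
\Bigl|\cE(t)-\Pi\,\norm{u(t)-v(t,\cdot,\bar u(t))}_1\Bigr|
\le L\sum_jp_j\iint|w_j(z')-\bar u(z)|\,\eta(z-z')\dd z'\dd x\le C\Pi\ell\sV .
\]
Use this at $t=0$ and $t=T$ in \eqref{eq:gronwall}, and divide by $\Pi$. As $\ell\le C(\sigma^2+\sigma\sqrt T)$, we obtain \eqref{eq:stability} with $\hat g=g/(C\Pi r)$, where $C$ is the constant in \eqref{eq:gmass}. The particles, and hence $\hat g$, depend only on $f,\bar u_0,r,T$.
\end{proof}

\subsection{Periodic and random media}\label{sec:media}

We first consider a periodic flux satisfying (A1). We use the following consequence of Aronson's Gaussian bounds \cite{Ar}. If $b$ is measurable and $|b|\le L$, the fundamental solution on the torus $\mathbb T^d$ of
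\begin{equation}\label{eq:linear}
\partial_ty+\dv(by)=\Delta y,
\end{equation}
over a time interval of length one, takes values between two constants $c$ and $C$. The equation conserves mass, so subtracting the constant $c$ from this kernel gives Doeblin's estimate
\begin{equation}\label{eq:doeblin}
\norm{y(t+1)}_{L^1(\mathbb T^d)}\le(1-c)\norm{y(t)}_{L^1(\mathbb T^d)}\qquad\text{if }\textstyle\int_{\mathbb T^d}y=0 .
\end{equation}
The difference of two solutions of \eqref{eq:micro} solves an equation of the form \eqref{eq:linear}.

The next lemma is known for time-independent fluxes \cite{Da1}. We include the proof to cover time dependence.

\begin{lemma}[Periodic equilibria]\label{lem:cell}
For each $\xi$ there is a unique bounded periodic solution $v_\xi$ of \eqref{eq:micro} with mean $\xi$. After enlarging $L$, assumptions {\rm(A2)} and {\rm(A3)} hold with $f$ as in Theorem~\ref{thm:periodic}, $\sigma=C$ and $e=0$.
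\end{lemma}

\begin{proof}
By \eqref{eq:doeblin}, the time-one map of \eqref{eq:micro} is a strict $L^1$ contraction on the bounded functions on $\mathbb T^d$ with mean $\xi$. Since $0$ is a solution, the upper kernel bound shows that its iterates are bounded in $L^\infty$. Hence it has a unique fixed point, which defines $v_\xi$, and $v_0=0$. The function $v_\xi-\xi$ has zero mean and solves the heat equation with source $-\dv[A(z,v_\xi)]$, where $|A|\le L$. H\"older and Schauder estimates \cite{LSU} bound it in a parabolic space $C^{1+\alpha/2,2+\alpha}$, uniformly in $\xi$.

The quotient $q=(v_{\xi'}-v_\xi)/(\xi'-\xi)$ is a periodic solution of \eqref{eq:linear} with mean one, where
\[
b=\int_0^1\partial_uA\bigl(z,v_\xi+\rho(v_{\xi'}-v_\xi)\bigr)\dd\rho .
\]
By \eqref{eq:doeblin}, such a solution is unique, and it is the limit of the iterates starting from the constant $1$. Thus $q\ge0$, and the kernel bounds give $c\le q\le C$. Schauder estimates bound $q$ in $C^{1+\alpha/2,2+\alpha}$. By compactness and uniqueness, as $\xi'\to\xi$ the quotient converges, with its derivatives, to the periodic solution $\mu$ with mean one of \eqref{eq:linear} with $b=\partial_uA(z,v_\xi)$. For the same reason $\mu$ and its derivatives are continuous in $\xi$. This proves (A2).

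The field $B(\cdot,\xi)$ is bounded and periodic, satisfies $\Dv B=0$, and has mean $(1,f'(\xi))$. Let $Y$ be the periodic solution with zero mean of $-\sum_{j=0}^d\partial_j^2Y=B-\bar B$. Then $|DY|\le C$ and $\Dv Y=0$. The matrix $\Sigma_{ij}=\partial_iY_j-\partial_jY_i$ satisfies $\Dv\Sigma=B-\bar B$.
\end{proof}

\begin{lemma}[Initial layer]\label{lem:layer}
Let $u$ solve \eqref{eq:micro} with datum $u_0\in L^1\cap L^\infty$. Let $q^0$ be the function given by the averages of $u_0$ on the unit cells, and let $V=\sum_{i=1}^d\norm{u_0(\cdot+\mathbf e_i)-u_0}_1$. Then for all $n\in\mathbb N$
\[
\norm{u(n)-v(0,\cdot,q^0)}_1\le CVn+C\norm{u_0}_1e^{-cn}.
\]
\end{lemma}

\begin{proof}
By periodicity and $L^1$ contraction, $\norm{u(n,\cdot+k)-u(n)}_1\le C|k|V$ for $k\in\Z^d$. For $i\in\Z^d$ let $I_i=i+[0,1)^d$. Let $U^i$ be the solution on $[n,n+1]$, periodic in $x$, which equals $u(n)$ on $I_i$ at time $n$. Kato's inequality, tested with $\exp(-\sqrt{1+|x-i|^2})$, gives
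\[
\norm{(u-U^i)(n+1)}_{L^1(I_i)}\le C\sum_{k\in\Z^d}e^{-|k|}\norm{u(n,\cdot+k)-u(n)}_{L^1(I_i)} .
\]
Summing over $i$,
\begin{equation}\label{eq:freeze}
\sum_i\norm{(u-U^i)(n+1)}_{L^1(I_i)}\le CV .
\end{equation}
Let $q^n$ be given by the cell averages of $u(n)$, and let $\Lambda_n=\norm{u(n)-v(0,\cdot,q^n)}_1$. The mean of $U^i$ is constant in time, so \eqref{eq:freeze} implies $\norm{q^{n+1}-q^n}_1\le CV$. Apply \eqref{eq:doeblin} to the difference between $U^i$ and the equilibrium with the same mean, and use \eqref{eq:freeze} again. We get $\Lambda_{n+1}\le(1-c)\Lambda_n+CV$. Hence
\[
\Lambda_n\le C\norm{u_0}_1e^{-cn}+CV,\qquad\norm{q^n-q^0}_1\le CVn,
\]
and the claim follows from $\mu\le C$.
\end{proof}

In passing from \eqref{eq:micro} to \eqref{eq:eps} we take $T=t/\eps$. Then $L^1$ norms are multiplied by $\eps^d$ and total variations by $\eps^{d-1}$. It therefore suffices to prove the main theorems for $\eps=1$.

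\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Part (i) follows from Theorem~\ref{thm:stability} and Lemma~\ref{lem:cell}.

For (ii), let $T\ge1$ and $n=\lfloor\sqrt T\rfloor$. Let $\tilde u$ be the entropy solution of \eqref{eq:effective} with datum $q^0$, and note that $\TV(q^0)\le V$. Apply Theorem~\ref{thm:stability} to $u(n+\cdot)$ and $\tilde u$. With Lemma~\ref{lem:layer} this gives
\[
\norm{u(T)-v(T,\cdot,\tilde u(T-n))}_1\le CV\sqrt T+C\norm{u_0}_1e^{-c\sqrt T}.
\]
By \eqref{eq:translations} and \eqref{eq:contraction}, $\norm{\tilde u(T-n)-\bar u(T)}_1\le CnV+\norm{q^0-\bar u_0}_1$. This concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Constants solve \eqref{eq:micro}, so (A2) holds with $\mu=1$. Moreover $B-\bar B=(0,b)$, where $b=\partial_uA(z,\xi)-f'(\xi)$. The field $b$ is centered and divergence free, and $|b|+|\nabla b|\le C$. All bounds below are uniform in $(z,\xi)$.

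Fix $T\ge2$. Let $H_\tau$ be the heat kernel on $\R^d$, and define, with convolution in $x$,
\[
K=\int_0^T\nabla H_\tau\dd\tau,\qquad S_{ij}=K_i*b_j-K_j*b_i\quad(1\le i,j\le d).
\]
Since $\dv b=0$, we have $\sum_j\partial_jS_{ij}=b_i-H_T*b_i$. The kernel satisfies $|K(x)|\le C|x|^{1-d}e^{-|x|^2/(8T)}$. Consequently $|\nabla S|\le C\norm K_1\le C\sqrt T$, and
\[
\sum_{i\in\Z^d}\norm K_{L^1(I_i)}^2\le C\varsigma^2,\qquad
\varsigma^2=\begin{cases}\log T,&d=2,\\1,&d\ge3.\end{cases}
\]
Split the cells into $3^d$ families, so that cells in one family are at distance at least $2$. Within a family, the contributions of the cells to a convolution with $b$ are independent, centered and bounded. Hoeffding's inequality gives
\[
\mathbb P(|S_{ij}|>\rho)\le Ce^{-c\rho^2/\varsigma^2},
\]
and a computation of the variance gives
\[
\mathbb E|H_T*b|^2\le C\sum_i\norm{H_T}_{L^1(I_i)}^2\le CT^{-d/2}\le C/T .
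\]
Choose $\sigma=C\varsigma\sqrt{\log T}\ge1$, with $C$ so large that $\mathbb P(|S_{ij}|>\sigma)\le C/T$. Define
\[
\Sigma_{ij}=\max\{-\sigma,\min\{S_{ij},\sigma\}\}\quad(i,j\ge1),\qquad\Sigma_{0j}=\Sigma_{j0}=0 .
\]
This matrix is skew-symmetric and Lipschitz in $x$. Assumption (A3) holds with an error $e$ such that
\[
|e|\le|H_T*b|+C\sqrt T\sum_{i,j}\ind_{\{|S_{ij}|>\sigma\}},\qquad\text{hence}\qquad\mathbb E|e|\le CT^{-1/2}.
\]
The weight $\hat g$ in Theorem~\ref{thm:stability} is deterministic. Taking expectations in \eqref{eq:stability},
\[
\mathbb E\norm{u(T)-\bar u(T)}_1\le C\TV(\bar u_0)\bigl(\sigma\sqrt T+\sigma^2+\sqrt T\bigr)\le C\TV(\bar u_0)\,\sigma\sqrt T .\qedhere
\]
\end{proof}

\section{Optimality and examples}\label{sec:examples}

\subsection{Optimality}

The effective equation carries a bump of small amplitude almost rigidly, whereas \eqref{eq:micro} spreads it over a length $\sqrt T$. The spreading is measured by Nash's argument \cite{Na}.

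\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Take $\eps=1$ and $T>0$. Let $\rho=c_0\sqrt T$, with $c_0=c_0(d,L)$ to be chosen. Let $\alpha>0$ be so small that $T|f'(\xi)-f'(0)|\le\rho$ for $\xi\in[0,\alpha]$. Set $\bar u_0=\alpha\ind_{\{|x|<\rho\}}$ and $M=\norm{\bar u_0}_1$, so that $\TV(\bar u_0)=dM/\rho$. In the frame moving with velocity $f'(0)$, the speed of propagation is at most $\rho/T$. Hence $\bar u(T)\ge0$ has mass $M$ and is supported in a ball $\mathcal B$ of radius $2\rho$.

In both settings $v$ is $C^1$ in $(z,\xi)$ and $\nabla v$ is $C^1$ in $(x,\xi)$. Substituting $u=v(z,P)$ in \eqref{eq:micro} gives
\[
B(z,P)\cdot DP=\dv\bigl[\mu(z,P)\nabla P\bigr].
\]
Since $\Dv B(\cdot,\xi)=0$, the product of the left hand side with $P$ equals $\Dv\int_0^P\xi B(z,\xi)\dd\xi$. Therefore the quantity
\[
\mathcal Q(t)=\int\!\!\int_0^{P(t,x)}\xi\,\mu(t,x,\xi)\dd\xi\dd x,
\]
which is comparable to $\norm{P(t)}_2^2$, satisfies $\mathcal Q'\le-c\norm{\nabla P}_2^2$. By $L^1$ contraction, $\norm{P(t)}_1\le CM$. Nash's inequality
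\[
\norm P_2^{2+4/d}\le C\norm{\nabla P}_2^2\norm P_1^{4/d}
\]
then yields $\mathcal Q'\le-cM^{-4/d}\mathcal Q^{1+2/d}$, and so $\norm{P(T)}_2\le CMT^{-d/4}$. For $c_0$ small,
\[
\int_{\mathcal B}|P(T)|\dd x\le Cc_0^{d/2}M\le M/2 .
\]
By \eqref{eq:equiv}, the error at time $T$ is at least $c\norm{P(T)-\bar u(T)}_1\ge cM\ge c\TV(\bar u_0)\sqrt T$.
\end{proof}

\subsection{Examples}

\begin{example}
The datum in Theorem~\ref{thm:optimal} depends on $\eps$. The exponent $1/2$ cannot be improved for a fixed datum either. If $A=0$ and $\bar u_0=\ind_{[0,1]^d}$, then \eqref{eq:eps} is the heat equation, $\bar u(t)=\bar u_0$, and the mass that has left the cube at time $t$ is at least $c\sqrt{\eps t}$ for $\eps t\le1$.
\end{example}

\begin{example}
Consider congested transport with $A(z,u)=\bigl(\bar U+\dv S(z)\bigr)u(1-u)$ for $u\in[0,1]$. Here $\bar U$ is a constant vector, and $S$ is any skew-symmetric $d\times d$ matrix field, bounded with its derivatives up to order four. Extend $u(1-u)$ to a smooth compactly supported function $m(u)$. Then (A2) and (A3) hold with $v(z,\xi)=\xi$, $f=m\,\bar U$, $\Sigma=m'(\xi)S$ in the space components, and $e=0$. For $u^\eps(0)=\bar u_0$, Theorem~\ref{thm:stability} gives
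\[
\norm{u^\eps(t)-\bar u(t)}_1\le C\TV(\bar u_0)\bigl(\sqrt{\eps t}+\eps\bigr).
\]
This applies to quasi-periodic stream matrices, and to every realization of a random one with these bounds, without any assumption on its law.
\end{example}

\phantomsection
\addcontentsline{toc}{section}{\refname}
\end{document}
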